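\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\hx}{\hat{x}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{The optimal rate of convergence in the Parisi formula for mixed $p$-spin spherical models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Parisi formula for the spherical mixed $p$-spin model is due to M. Talagrand for even mixtures and to W.-K. Chen in general. We prove that for every mixture, at every positive temperature, the free energy of the $N$-spin system differs from the Parisi value by $O(N^{-2/3})$. Odd interactions and a Gaussian external field are allowed, and nothing is assumed about the Parisi measure. The order $N^{-2/3}$ is attained by the $2$-spin model at low temperature.
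\end{abstract}

{Keywords: Parisi formula, spherical spin glass, finite-size correction}

\section{Introduction and main results.}

A. Crisanti and H. J. Sommers \cite{CS92} studied the spherical spin glass as a relative of the Sherrington-Kirkpatrick (SK) model in which Parisi's solution takes a closed form. Their formula for the limiting free energy was proved for even mixtures by M. Talagrand \cite{Tal06}, starting from F. Guerra's interpolation \cite{Gue03}. W.-K. Chen \cite{Chen13} proved it for all mixtures, by combining a spherical version of the Aizenman-Sims-Starr scheme \cite{ASS03} with D. Panchenko's ultrametricity theorem \cite{Pan13}. The formula has since received a constructive proof \cite{HS}. It has also been extended to vector spins \cite{Ko,HBC} and to several species, first with convex interactions \cite{BS22} and recently with arbitrary ones \cite{CM}.

Much less is known about the speed of convergence. The argument of \cite{Chen13} passes to subsequential limits of Gibbs measures and gives no rate. Precise expansions exist for special spherical models, such as the $2$-spin model \cite{BL16} and the pure $p$-spin model at very low temperature \cite{Sub17}, but we know of no rate that covers all mixtures. For discrete spins there has been recent progress. P. M. Aronow and P. Lopatto \cite{AL} obtained the rate $N^{-1/2}$ for the SK model without external field, and improved it to $N^{-2/3}$ at low temperature using that the Parisi measure is then supported on an interval. F.-H. Ho \cite{Ho} obtained $N^{-1/4}$ for general interactions and finitely many spin values.

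In this paper we prove the rate $N^{-2/3}$ for all spherical mixtures, and we show that no better rate holds for this class. We borrow two ideas from \cite{AL}, which is the closest earlier work: the order parameter is optimized at every time of Guerra's interpolation, and overlap fluctuations are bounded by the Brascamp-Lieb inequality. By themselves these lead to the order $N^{-1/2}$, because the bounds deteriorate at the lowest levels of the hierarchy. For the lower bound on the free energy, we freeze part of each optimizer as the interpolation runs. A badly placed optimizer then produces a gain that pays for its error. In the hardest case the $2$-spin interaction is left out of the interpolation and is treated by a martingale construction. For the upper bound the obstacle is the odd interactions, since Talagrand's positivity principle is not accurate enough. We replace it by a third moment estimate.

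Let us describe the model. Denote by $\lambda_N$ the uniform probability measure on the unit sphere $S_N$ of $\R^N$. A \emph{mixture} is a function $\xi(s)=\sum_{p\geq1}\beta_p^2s^p$ with $\beta_p\geq 0$ and $\xi(2)<\infty$. With i.i.d.\ standard Gaussian coefficients $g_{i_1,\ldots,i_p}$, set
\[
H_N(\sigma)=\sqrt N\sum_{p\geq1}\beta_p\sum_{i_1,\ldots,i_p\leq N}g_{i_1,\ldots,i_p}\sigma_{i_1}\cdots\sigma_{i_p},
\qquad Z_N=\int_{S_N}e^{H_N}d\lambda_N .
\]
Thus $\E H_N(\sigma^1)H_N(\sigma^2)=N\xi(\sigma^1\cdot\sigma^2)$. After rescaling the sphere, this is exactly the setting of \cite{Chen13}.

Next we recall the variational formula. A \emph{profile} is a bounded, nondecreasing, right-continuous function $q:[0,1)\to[0,\infty)$, and points of $[0,1)$ are called \emph{levels}. We write $x_q(s)=|\{u:q(u)\leq s\}|$ for the distribution function of $q$. If $\sup q\leq\hat q<1$, put $\hx_q(s)=\int_s^1x_q$ and
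\[
\cS(q)=\int_0^{\hat q}\frac{ds}{\hx_q(s)}+\log(1-\hat q),\qquad
\cQ(q)=\frac12\Bigl(\xi(1)-\int_0^1\xi(q(u))du+\cS(q)\Bigr).
\]
These do not depend on $\hat q$. The number $\cP(\xi)=\inf_q\cQ(q)$ is the Parisi value in its Crisanti-Sommers form (see Theorem 4.1 in \cite{Tal06}). The main theorem of \cite{Chen13} states that $N^{-1}\E\log Z_N\to\cP(\xi)$.

\begin{theorem}[The quantitative Parisi formula]\label{main}
For every mixture $\xi$ there is a constant $C=C(\xi)$ such that, for all $N\geq1$,
\begin{equation}\label{eq:main}
\Bigl|\frac1N\E\log Z_N-\cP(\xi)\Bigr|\leq CN^{-2/3}.
\end{equation}
If $\xi(s)=\beta_2^2s^2$ with $2\beta_2^2>1$, then $\cP(\xi)-N^{-1}\E\log Z_N\geq cN^{-2/3}$ for some $c>0$ and all large $N$.
\end{theorem}

\noindent The second assertion follows from known random matrix estimates, as in \cite{BL16}. For other mixtures the error can of course be smaller. The proof of \eqref{eq:main} uses neither ultrametricity nor the existence of the limit. Below, $N$ is large, and $C,c$ are positive constants that depend only on $\xi$ unless we say otherwise. For a function $\varphi$ we write
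\[
\Delta_\varphi(a,b)=\varphi(a)-\varphi(b)-\varphi'(b)(a-b),\qquad \theta_\varphi(b)=b\varphi'(b)-\varphi(b).
\]

\section{Overlap estimates for spherical models.}

We first add a hierarchical external field to the model. Fix a profile $\gamma$ and $T\geq\sup\gamma$, and write $x=x_\gamma$. Let $\Phi$ solve the Parisi equation on $[0,T]\times\R^N$,
\begin{equation}\label{pde}
\partial_t\Phi+\frac N2\bigl(\tr\nabla^2\Phi+x(t)|\nabla\Phi|^2\bigr)=0,\qquad
\Phi(T,z)=\log\int e^{H_N(\sigma)+z\cdot\sigma}d\lambda_N(\sigma),
\end{equation}
and define
\[
F(\xi,\gamma)=\frac1N\E\Phi(0,0)-\frac{\xi(1)}2-\frac T2 .
\]
This does not depend on $T$, and $F(\xi,0)=N^{-1}\E\log Z_N-\xi(1)/2$.

Let $B$ be a standard Brownian motion in $\R^N$, independent of $H_N$, and let $\cF_t$ be generated by $H_N$ and $(B_s)_{s\leq t}$. Let
\[
dX_t=Nx(t)\nabla\Phi(t,X_t)dt+\sqrt N\,dB_t,\qquad X_0=0.
\]
Given $\cF_T$, sample $\sigma$ from the Gibbs measure of $H_N(\sigma)+X_T\cdot\sigma$. We write $\E_t$ and $\Cov_t$ for conditioning on $\cF_t$, and set
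\[
m_t=\E_t\sigma=\nabla\Phi(t,X_t),\qquad V_t=\Cov_t(\sigma,\sigma),\qquad K_t=\nabla^2\Phi(t,X_t).
\]
For a level $u$, take two copies of this construction that agree up to time $\gamma(u)$ and are conditionally independent afterwards. Their overlap is denoted by $R_u=\sigma^1\cdot\sigma^2$. For every $p\geq1$,
\begin{equation}\label{mono}
\E R_u^p=\E|\E_{\gamma(u)}\sigma^{\otimes p}|^2\quad\text{is nonnegative and nondecreasing in $u$.}
\end{equation}

We will use four standard facts; see \cite{Gue03,AC15} and, for the $N$-dimensional form, \cite{AL} and Section 3 of \cite{Ho}. For step profiles they follow from the Cole-Hopf formula. They extend to all profiles by approximation, because the spatial derivatives of $\Phi$ of each positive order are bounded uniformly in $\gamma$ and $H_N$.
\begin{enumerate}
\item[(F1)] $\Phi(t,z)$ is jointly convex in $z$ and the Gaussian coefficients, and $\nabla^2\Phi$ is bounded and continuous.
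\item[(F2)] For every square integrable adapted process $(a_t)$, with the expectation taken in $B$,
\[
\Phi(0,0)\geq\E\Bigl[\Phi\Bigl(T,\sqrt NB_T+N\int_0^Tx(t)a_tdt\Bigr)-\frac N2\int_0^Tx(t)|a_t|^2dt\Bigr].
\]
\item[(F3)] For every bounded function $f$ of $\sigma$,
\[
d\,\E_tf=\sqrt N\,D_tf\cdot dB_t,\qquad D_tf=\int_0^1\E_t\Cov_{t\vee\gamma(u)}(f,\sigma)du.
\]
In particular, $dm_t=\sqrt NK_tdB_t$ and $K_t\succeq x(t)V_t$.
\item[(F4)] Suppose that $\xi_s$ and $\gamma_s$ are linear combinations of finitely many fixed mixtures and profiles, with nonnegative $C^1$ coefficients. Then
\[
\frac d{ds}F(\xi_s,\gamma_s)=-\frac12\int_0^1\E\bigl[\dot\xi_s(R_u)+\dot\gamma_s(u)R_u\bigr]du.
\]
For fixed $N$, both $F$ and this integral are continuous in the coefficients and in the profiles, for $L^1$ convergence of uniformly bounded profiles.
\end{enumerate}
The matrix norm $\|\cdot\|$ is the Frobenius norm, and the constants in this section are absolute.

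\medskip
\noindent{\bf A third moment estimate.} By (F3),
\begin{equation}\label{second}
N\E\int_0^tx(s)^2\|V_s\|^2ds\leq\E|m_t|^2 .
\end{equation}
Bounds of this kind are familiar from stochastic localization \cite{Eld20}. However, \eqref{second} only controls the \emph{square} of the probability that $\sigma-m_t$ is large in a given direction. The next lemma controls the probability itself.

\begin{lemma}\label{third}
Let $\tau\leq T$ be a stopping time and $y$ an $\cF_\tau$-measurable vector. Then
\begin{equation}\label{third1}
N\E_\tau\int_\tau^Tx(t)^2|y\cdot(\sigma-m_t)|^3dt\leq9|y|^3.
\end{equation}
Moreover,
\begin{equation}\label{third2}
N\E\int_0^Tx(t)^2|m_t\cdot(\sigma-m_t)|^3dt\leq C.
\end{equation}
\end{lemma}

\begin{proof}
Assume $|y|=1$ and put $Y=y\cdot\sigma$. For $s\in(-1,1)$ let $f=1_{\{Y\leq s\}}$ and $P_t=\E_tf$. Since $f$ is a nonincreasing function of $Y$, the covariance of $f$ and $Y$ is nonpositive under every probability measure. So (F3) gives
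\[
|D_tf|\geq-y\cdot D_tf\geq-x(t)\Cov_t(f,Y)\geq x(t)P_t(\E_tY-s)_+ .
\]
It\^o's formula for $P_t\log P_t\in[-1/e,0]$ then yields
\[
N\E_\tau\int_\tau^Tx(t)^2P_t(\E_tY-s)_+^2dt\leq2/e.
\]
The integral of $P_t(\E_tY-s)_+^2$ over $s$ is $\E_t(\E_tY-Y)_+^3/3$. Adding the resulting bounds for $y$ and $-y$ proves \eqref{third1}, because $24/e<9$.

For $l\geq0$, let $m^l$ be the piecewise constant process that starts at $m_0$ and is reset to $m_t$ whenever its distance from $m_t$ reaches $2^{-l}$. As $m$ is a continuous martingale in the unit ball, the expected number of resets is at most $4^l$. Write $m=\sum_{l\geq0}y^l$, where $y^0=m^0$ and $y^l=m^l-m^{l-1}$. Then $|y^l|\leq3\cdot2^{-l}$, and $y^l$ has on average at most $C4^l$ intervals of constancy. Applying \eqref{third1} at the start of each interval, we see that $y_t^l\cdot(\sigma-m_t)$ has norm at most $C(8^{-l}4^l)^{1/3}$ in $L^3(Nx(t)^2dt\,d\Pb)$. Summing over $l$ gives \eqref{third2}.
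\end{proof}

\noindent As a consequence, the tail of the overlap at a low level can be read off from higher levels.

\begin{lemma}\label{tail}
Let $u\leq u'<u''$ be levels with $u'>0$ and $\gamma(u')<\gamma(u'')$. For $b,\rho>0$,
\[
\Pb(|R_u|>b+3\rho)\leq2\sup_{t\leq\gamma(u'')}\Pb(|m_t|^2>b)
+\frac{18\,b^{3/2}\rho^{-3}+\rho^{-2}\E R_{u''}}{N(u')^2(\gamma(u'')-\gamma(u'))}.
\]
\end{lemma}

\begin{proof}
Let $t_1,t_2$ be independent and uniform on $[\gamma(u'),\gamma(u'')]$. On this interval $x\geq u'$. For the two copies defining $R_u$, set $a^i=m^i_{t_i}$ and $\eta^i=\sigma^i-a^i$, so that
\[
R_u=a^1\cdot a^2+a^1\cdot\eta^2+a^2\cdot\eta^1+\eta^1\cdot\eta^2 .
\]
If $|a^1|^2\leq b$ and $|a^2|^2\leq b$, the event in question forces one of the last three terms to exceed $\rho$ in absolute value. For $a^1\cdot\eta^2$, condition on the first copy and apply \eqref{third1} to the second, followed by Markov's inequality. The term $a^2\cdot\eta^1$ is symmetric. Finally, $\E(\eta^1\cdot\eta^2)^2=\E\tr(V^1_{t_1}V^2_{t_2})\leq\E\|V_{t_1}\|^2$, which is bounded by \eqref{second}.
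\end{proof}

\noindent{\bf The variance of the overlap.} The next lemma is a variant of the interval estimate of Aronow and Lopatto \cite{AL}. The observable $L_w$, the inequality \eqref{BL} and the comparison with averages over neighboring levels are theirs. Rotations take the place of their gauge symmetry.

\begin{lemma}\label{block}
Let $0<u<1$, $k>0$ and $0<r\leq1$, with $r=1$ if $4u>1$. Suppose that $\E\|K_{\gamma(w)}\|^2\leq1/k$ and $\E R_w\leq r$ for all levels $w\in[u/2,4u]$. Then
\begin{equation}\label{block1}
\int_u^{2u\wedge1}\Var(R_w)dw\leq C\Bigl(\frac{r^{2/3}}{k^{2/3}u^{1/3}}+\frac1{ku}\Bigr).
\end{equation}
If $4u\leq1$, then also
\begin{equation}\label{block2}
\E(|m_t|^2-r)_+^2\leq\frac C{ku^2}\qquad\text{for }t\leq\gamma(3u).
\end{equation}
\end{lemma}

\begin{proof}
In this proof a level $w$ in a subscript of $m,K,V$ stands for the time $\gamma(w)$. Put $L_w=\sigma\cdot m_w-|m_w|^2/2$. We first show that for every interval $I$ of levels,
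\begin{equation}\label{BL}
\Var\int_IL_wdw\leq\int_I\E\tr(K_wV_w)dw .
\end{equation}
By approximation we may take $\gamma$ to be a step function and $\xi$ a polynomial, so that only finitely many Gaussian variables are involved. Write $\Phi_w=\Phi(\gamma(w),X_{\gamma(w)})$. By Girsanov's theorem and \eqref{pde}, the law of $(g,X)$ given $\sigma$ has density proportional to
\[
\exp\Bigl(H_N(\sigma)+X_T\cdot\sigma-\int_0^1\Phi_wdw\Bigr)
\]
with respect to the law of $(g,\sqrt NB)$. By (F1), its Lebesgue density is $e^{-U}$ with $U$ strictly convex and $D^2U\succeq\int_0^1D^2\Phi_wdw$. The derivative of $L_w$ in a direction $e=(\dot g,\dot X)$ equals the joint Hessian of $\Phi(\gamma(w),\cdot)$ in $(g,z)$, evaluated on the pair $(0,\sigma-m_w)$ and $(\dot g,\dot X_{\gamma(w)})$. So by the Cauchy-Schwarz inequality,
\[
\Bigl(\partial_e\int_IL_wdw\Bigr)^2\leq D^2U[e,e]\int_I(\sigma-m_w)\cdot K_w(\sigma-m_w)dw .
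\]
The Brascamp-Lieb inequality \cite{BrL}, $\Var h\leq\E[\nabla h\cdot(D^2U)^{-1}\nabla h]$, therefore bounds the variance given $\sigma$ by the conditional mean of the last integral. By rotational invariance, $\E[L_w|\sigma]$ does not depend on $\sigma$. This proves \eqref{BL}.

Put $\kappa^2=1/(ku^2)$. Since $K_w\succeq wV_w$, for levels in $[u/2,4u]$ we have $\E\|V_w\|^2\leq4\kappa^2$. By \eqref{BL}, the average of $L$ over an interval of such levels of length $h$ has variance at most $2\kappa^2u/h$. Let $\bar L$ be the average over $[3u,4u]$. For $t\leq\gamma(3u)$ we have $|m_t|^2\leq2\E_t\bar L$, while $2\E\bar L\leq r$. This gives \eqref{block2}. If $4u>1$, the left side of \eqref{block2} vanishes for all $t$.

Expanding $R_w$ and $L_w$ around $m_w$ gives
\[
\Var R_w=\Var|m_w|^2+2\E\,m_w\cdot V_wm_w+\E\|V_w\|^2\leq4\Var L_w+4\kappa^2 ,
\]
so it remains to bound $\Var L_w$. Let $J=[u/2,3u\wedge1]$. For levels $w<w'$ in $J$, with $d=m_{w'}-m_w$,
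\begin{equation}\label{incr}
L_{w'}-L_w=(\sigma-m_{w'})\cdot d+|d|^2/2\geq(\sigma-m_{w'})\cdot d .
\end{equation}
We have $|d|^2\leq4r+Y$ with $Y=2(|m_w|^2-r)_++2(|m_{w'}|^2-r)_+$, and hence $|d|^4\leq8r|d|^2+4Y^2$. Using \eqref{block2},
\[
\E((\sigma-m_{w'})\cdot d)^2\leq\E\|V_{w'}\||d|^2\leq C\kappa\bigl(r(\E R_{w'}-\E R_w)\bigr)^{1/2}+C\kappa^2 .
\]
Suppose that $[w-h,w+h]$ lies in the interior of $J$, and let $\ell=\E R_{w+h}-\E R_{w-h}$. Using \eqref{incr}, bound $L_w$ from above through the average of $L$ over $[w,w+h]$, and from below through the average over $[w-h,w]$. The means of these averages differ from $\E L_w$ by at most $\ell/2$. Thus
\begin{equation}\label{window}
\Var L_w\leq C\bigl(\kappa^2u/h+\ell^2+\kappa\sqrt{r\ell}+\kappa^2\bigr).
\end{equation}
We also always have $\Var L_w\leq\E|m_w|^4+\E\|V_w\||m_w|^2\leq C(r^2+\kappa^2)$.

Let $\nu$ be the Stieltjes measure of $w\mapsto\E R_w$ on $J$, plus an atom of mass $r$ at each end of $J$. Set $M(w)=\sup_{h>0}\nu([w-h,w+h])/h$. If $\kappa^2uM<r^3$, take $h=(\kappa^2u)^{1/3}M^{-2/3}$. Then $\nu([w-h,w+h])\leq hM<r$, so \eqref{window} applies with $\ell\leq hM$. Otherwise use the bound $C(r^2+\kappa^2)$. In both cases,
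\[
\Var L_w\leq C\bigl((\kappa^2uM)^{2/3}+\kappa\sqrt r(\kappa^2uM)^{1/6}+\kappa^2\bigr).
\]
The Hardy-Littlewood inequality $|\{M>t\}|\leq Cr/t$ implies $\int_u^{2u}(uM)^\alpha dw\leq Cur^\alpha$ for $\alpha=1/6$ and $\alpha=2/3$. So the integral of $\Var L_w$ is at most $Cu(\kappa^{4/3}r^{2/3}+\kappa^2)$, which is \eqref{block1}.
\end{proof}

\section{A quantitative scheme for the lower bound.}

The main result of this section plays the role that the Aizenman-Sims-Starr scheme plays in \cite{Chen13}. Assume $\beta_1=0$ and write
\[
\xi(s)=vs^2/2+\xi_1(s),\qquad\text{where } v=0\text{ or }v=\xi''(0).
\]
Only $\xi_1$ will be interpolated. Let $\psi\geq0$ be a $C^2$ function on $[0,1]$ such that $\zeta=\xi_1+\psi$ satisfies $\zeta'(0)=0$ and $\zeta''>0$ on $[0,1]$.

For $0<s\leq1$, we call a pair of profiles $(q,\gamma)$ \emph{$s$-stationary} if $\gamma-s\zeta'(q)/2$ is nondecreasing and, in the model with mixture $\xi-s\xi_1$ and field $\gamma$,
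\begin{equation}\label{stat}
\E R_u=q(u),\qquad\E\|K_{\gamma(u)}\|^2\leq\frac2{Ns\,\zeta''(q(u))}\qquad\text{for all levels }u.
\end{equation}
The \emph{error} of the pair is $\cE(q,\gamma)=\int_0^1\bigl(\E\xi_1(R_u)-\xi_1(q(u))\bigr)du$.

\begin{theorem}\label{scheme}
For every $n\geq2$ there are a profile $\bar q$ with $\sup\bar q<1$ and $(i/n)$-stationary pairs $(q_i,\gamma_i)$, $1\leq i<n$, such that
\begin{align*}
\frac1N\E\log Z_N\geq{}&\cQ(\bar q)-\frac12\int_0^1\psi(\bar q)du
+\frac1{4n}\sum_{i=1}^{n-1}\Bigl(\int_0^1\Delta_\zeta(\bar q,q_i)du-2\cE(q_i,\gamma_i)\Bigr)\\
&-CN^{-2/3}-o_n(1).
\end{align*}
Here $C$ depends only on $v$ and on an upper bound for $\zeta'(1)$, and $o_n(1)\to0$ as $n\to\infty$ with $N$ and $\zeta$ fixed.
\end{theorem}

\noindent At the end of the interpolation we will be left with a $2$-spin model in a hierarchical field, and we treat this model first. We need one identity. Let $y:[0,T]\to[0,1)$ be continuous and strictly increasing, and let $q=y\circ\gamma$. Then $\hx_q(y(t))+x_\gamma(t)y(t)=1-\int_{\{\gamma>t\}}q\,du$, and so
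\begin{equation}\label{fubini}
\int_0^T\bigl(\hx_q(y(t))+x_\gamma(t)y(t)\bigr)dt=T-\int_0^1\gamma q\,du.
\end{equation}

\begin{lemma}\label{twospin}
Let $\xi(s)=vs^2/2$ with $v\geq0$, and let $\gamma(0)>0$. There is a profile $\bar q$ with $\sup\bar q<1$ such that
\[
F(\xi,\gamma)\geq\frac12\cS(\bar q)-\frac12\int_0^1\Bigl(\frac v2\bar q^2+\gamma\bar q\Bigr)du-CN^{-2/3},
\]
where $C$ depends only on $v$ and on an upper bound for $\gamma$.
\end{lemma}

\begin{proof}
\emph{Step 1: a deterministic matrix.} We have $H_N(\sigma)=\frac N2\sigma\cdot G\sigma$, where $G$ is a GOE matrix with off-diagonal variance $v/N$. The number $\Phi(0,0)$ is a convex function of $G$, invariant under orthogonal conjugation. By \cite{DE02}, $G$ is conjugate to a tridiagonal matrix with centered diagonal whose off-diagonal entries are distributed as $\sqrt{v/N}\chi_{N-i}$, $1\leq i<N$. The sign of any one of these entries can be changed by a conjugation, so $\Phi(0,0)$ is nondecreasing in their absolute values. By Jensen's inequality and $\E\chi_k\geq\sqrt{k-1}$, we may replace $G$ by the tridiagonal matrix $J$ with zero diagonal and off-diagonal entries $\sqrt{v(N-1-i)/N}$.

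The eigenvalues of $J$ are $0$ and $\sqrt{v/N}$ times the zeros of the Hermite function $h(t)=\mathrm{He}_{N-1}(t)e^{-t^2/4}$. This function solves $h''+Qh=0$ with $Q(t)=N-\frac12-t^2/4$. On $\{Q>0\}$, in the variable $\int\sqrt Q$, the function $U=Q^{1/4}h$ solves
\[
U''+\Bigl(1+\frac{5(Q')^2-4QQ''}{16Q^3}\Bigr)U=0,
\]
where $Q',Q''$ are derivatives in $t$. The coefficient is at least $1$. By Sturm's comparison theorem, an interval on which $\pi^{-1}\int\sqrt Q>k$ contains at least $k$ zeros. Note that $\pi^{-1}\sqrt Q$ is a semicircle density of total mass $N-\frac12$.

Let $\ell_k$ be the point above which the semicircle law of variance $v$ has mass $k/N$, with $\ell_0=2\sqrt v$. Let $\mathsf g$ be the Stieltjes transform of this law, so that $z=1/\mathsf g(z)+v\mathsf g(z)$ for $z>2\sqrt v$. (If $v=0$, then $\ell_k=0$.) Let $J'$ be the compression of $J$ to any hyperplane, with eigenvalues $\lambda_1'\geq\lambda_2'\geq\cdots$. The quantile function of the semicircle law is H\"older continuous with exponent $2/3$. So the count of zeros and Cauchy interlacing give $\lambda_k'+\varepsilon\geq\ell_{k-1}$ for $k\leq N-2$, where $\varepsilon=CN^{-2/3}$. Consequently, for every $z>\lambda_1'$,
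\begin{equation}\label{resolvent}
z+\varepsilon>2\sqrt v,\qquad\frac1N\tr(z-J')^{-1}\geq\Bigl(1-\frac2N\Bigr)\mathsf g(z+\varepsilon).
\end{equation}

\emph{Step 2: the profile.} Take $T=\sup\gamma+N$ and $x=x_\gamma$. For $z_0>2\sqrt v$ let
\[
A(t)=\mathsf g\Bigl(z_0+\int_0^tx\Bigr),\qquad y(t)=\int_0^t\frac{A^2}{1-vA^2}.
\]
Then $\dot A=-x\dot y$, so $y+A$ is constant after time $\sup\gamma$. This constant is less than $1$ when $z_0\geq C$. It tends to infinity as $z_0\downarrow2\sqrt v$, because $x=0$ on $[0,\gamma(0))$. Choose $z_0$ so that it equals $1$, and put $\bar q=y\circ\gamma$. Then $\hx_{\bar q}(y(t))=A(t)$, and $1-y(T)=A(T)$ is of order $1/N$.

\emph{Step 3: a martingale.} We build a control for (F2) whose increments are orthogonal to its current position, in the spirit of Subag's algorithm \cite{Sub21}. Take a partition $(t_i)$ of $[0,T]$ and $a_0=0$. Given $a_{t_i}$, set
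\[
\delta=t_{i+1}-t_i,\qquad d=y(t_{i+1})-y(t_i),\qquad w=(B_{t_{i+1}}-B_{t_i})/\sqrt N .
\]
Let $J'$ be the compression of $J$ to a hyperplane orthogonal to $a_{t_i}$. Choose $z>\lambda_1'$ so that $W=(z-J')^{-1}$, extended by zero to $\R^N$, satisfies $\delta N^{-1}\tr W^2=d$. Let $a$ be constant on $[t_i,t_{i+1})$ and $a_{t_{i+1}}=a_{t_i}+Ww$. Then $\E_{t_i}|Ww|^2=d$, and by \eqref{resolvent},
\[
\E_{t_i}\Bigl[\frac12Ww\cdot JWw+w\cdot Ww\Bigr]=\frac12\Bigl(zd+\frac\delta N\tr W\Bigr)
\geq\Bigl(1-\frac2N\Bigr)\sqrt{d(\delta+vd)}-\frac{\varepsilon d}2 .
\]
Here we used $d/\mathsf g+(\delta+vd)\mathsf g\geq2\sqrt{d(\delta+vd)}$. By orthogonality, $|a_T|^2$ is the sum of the squared increments. It has mean $y(T)$ and variance at most $2\sum d^2$, which vanishes with the mesh.

For a vector $a$ with $|a|^2=y(T)$, restrict the integral defining $\Phi(T,z)$ to the slab $|a|-N^{-10}\leq\sigma\cdot a/|a|\leq|a|$. Jensen's inequality and $1-y(T)\leq C/N$ give
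\[
\Phi(T,z)\geq z\cdot a+\frac N2a\cdot Ja+\frac N2\log(1-y(T))-C\log N-N^{-10}|z|.
\]
Use this in (F2), with $a_T$ rescaled to have squared norm $y(T)$, and let the mesh tend to zero. Since $a$ is a martingale, we obtain
\[
\frac{\Phi(0,0)}N\geq\Bigl(1-\frac2N\Bigr)\int_0^T\sqrt{\dot y(1+v\dot y)}\,dt+\frac12\int_0^Txy\,dt+\frac12\log(1-y(T))-CN^{-2/3}.
\]
Now $\sqrt{\dot y(1+v\dot y)}=\dot y/A=A(1+v\dot y)$. Its integral is $O(\log N)$, so the factor $1-2/N$ can be dropped. Taking the mean of the last two expressions, the main terms become
\[
\frac12\cS(\bar q)+\frac v2\int_0^{y(T)}\hx_{\bar q}(s)ds+\frac12\int_0^T(A+xy)dt .
\]
The middle term is $\frac v4(1-\int_0^1\bar q^2du)+O(N^{-2})$, and the last is given by \eqref{fubini}. Subtracting $v/4+T/2$ completes the proof.
\end{proof}

\noindent{\bf Proof of Theorem \ref{scheme}.} Let $s_i=i/n$, $\Theta(q)=\int_0^1\theta_\zeta(q)du$ and $q_0=0$. Given $q_0,\ldots,q_{i-1}$, define for profiles $q\leq1$
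\begin{align*}
\Gamma_i[q](u)&=\frac{1+u}N+\frac1{2n}\sum_{l<i}\zeta'(q_l(u))+\frac{s_i}2\zeta'(q(u)),\\
J_i(q)&=F(\xi-s_i\xi_1,\Gamma_i[q])+\frac1{4n}\sum_{l<i}\Theta(q_l)+\frac{s_i}4\Theta(q).
\end{align*}
Thus half of the field is frozen at the earlier profiles and half is free. For $1\leq i\leq n$, let $q_i$ minimize $J_i$, which is possible by compactness in $L^1$. Put $\gamma_i=\Gamma_i[q_i]$.

We check that $(q_i,\gamma_i)$ is $s_i$-stationary. The function $\tilde q(u)=\E R_u$ is a profile bounded by $1$. So we may move $\zeta'(q_i)$ along the segment towards $\zeta'(\tilde q)$. The derivative of $\theta_\zeta(q)$ with respect to $\zeta'(q)$ is $q$. By minimality and (F4),
\[
\int_0^1(q_i-\tilde q)\bigl(\zeta'(\tilde q)-\zeta'(q_i)\bigr)du\geq0,
\]
which forces $\tilde q=q_i$. For $u<u'$, (F3) now gives
\[
N\int_{\gamma_i(u)}^{\gamma_i(u')}\E\|K_t\|^2dt=q_i(u')-q_i(u).
\]
The length of the interval of integration is positive and at least $\frac{s_i}2(\zeta'(q_i(u'))-\zeta'(q_i(u)))$. Dividing by it and letting $u'\downarrow u$ proves \eqref{stat}.

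Next, $\Gamma_{i+1}[q_i]=\gamma_i+\zeta'(q_i)/n$. By (F4) and uniform continuity on a compact set, for $1\leq i<n$,
\begin{align*}
J_{i+1}(q_{i+1})\leq J_{i+1}(q_i)
&=J_i(q_i)+\frac1{2n}\int_0^1\E\bigl[\xi_1(R_u)-\zeta'(q_i)R_u+\theta_\zeta(q_i)\bigr]du+o(1/n)\\
&\leq J_i(q_i)+\frac1{2n}\cE(q_i,\gamma_i)+o(1/n),
\end{align*}
uniformly in $i$. In the last line we used $\E R_u=q_i(u)$ and $\zeta\geq\xi_1$. The step $i=0$ costs $O(1/n)$, and $J_0\leq F(\xi,0)$ by (F4) and \eqref{mono}.

Finally, apply Lemma \ref{twospin} to $\gamma_n$. Let $\omega_i=1/(2n)$ for $i<n$ and $\omega_n=1/2$. These weights sum to $1$, and $\theta_\zeta(q_i)-\zeta'(q_i)\bar q=\Delta_\zeta(\bar q,q_i)-\zeta(\bar q)$. Therefore
\[
J_n(q_n)\geq\cQ(\bar q)-\frac{\xi(1)}2-\frac12\int_0^1\psi(\bar q)du+\frac12\sum_{i=0}^n\omega_i\int_0^1\Delta_\zeta(\bar q,q_i)du-CN^{-2/3}.
\]
Since $\Delta_\zeta\geq0$, we may discard the terms $i=0$ and $i=n$. Summing the steps finishes the proof.\hfill$\Box$

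\section{Proof of the quantitative Parisi formula.}

We begin with the variational problem. The infimum of $\cQ$ is attained at a profile $q_*$ with $\sup q_*<1$. Write $x_*=x_{q_*}$ and $\hx_*=\hx_{q_*}$, and let $\mu$ be the measure with distribution function $x_*$. On $[0,1)$, define $\xi_0$ and $f$ by
\[
\xi_0(0)=\xi_0'(0)=0,\qquad\xi_0''=\hx_*^{-2},\qquad f=\xi-\xi_0 .
\]
A profile is the minimizer if and only if its measure is supported on the set where the corresponding $f$ is maximal. For these facts see Proposition 2.1 in \cite{Tal06}, which is stated for general mixtures in Section 1 of \cite{HS}. Since $f'(0)\geq0$, it follows that $f'=0$ and $f''\leq0$ on $\supp\mu$.

For any profile $q$ with $\sup q<1$, expand $1/\hx_q$ around $1/\hx_*$ and integrate by parts twice. This gives
\begin{equation}\label{gap}
2(\cQ(q)-\cP(\xi))=\int_0^1(\max f-f(q))du+\int_0^1\frac{(\hx_q-\hx_*)^2}{\hx_q\hx_*^2}ds .
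\end{equation}
The last integral is at least $\|\hx_q-\hx_*\|_2^2$. We will also use that if $x_q-x_*\geq\kappa$, or $x_*-x_q\geq\kappa$, on an interval of length $\ell$, where $\kappa>0$, then
\begin{equation}\label{slope}
\|\hx_q-\hx_*\|_2^2\geq\kappa^2\ell^3/12 .
\end{equation}

\medskip
\noindent{\bf The upper bound.} When $\xi$ is not convex on $[-1,1]$, the remainder in Guerra's interpolation has no sign. We add a small field at every relevant level, so that Lemma \ref{third} applies. Its cost is of second order because $q_*$ is a critical point.

\begin{proposition}\label{upper}
For every mixture, $N^{-1}\E\log Z_N\leq\cP(\xi)+CN^{-2/3}$.
\end{proposition}

\begin{proof}
Let $u_0=\mu(\{\xi''=0\})$ and $\phi(u)=(u-u_0)_+$. For $0\leq s\leq1$ set
\[
\delta(s)=N^{-1/3}s^{2/3},\qquad\gamma_s=s\xi'(q_*)+\delta(s)\phi .
\]
Applying (F4) to $((1-s)\xi,\gamma_s)$, we get
\begin{equation}\label{guerra}
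F(\xi,0)=F(0,\gamma_1)+\frac12\int_0^1\bigl(\theta_\xi(q_*)+\delta(1)\phi q_*\bigr)du-\frac12\int_0^1ds\int_0^1I_s(u)du,
\end{equation}
where $I_s(u)=\E[\Delta_\xi(R_u,q_*(u))-\dot\delta(s)\phi(u)(R_u-q_*(u))]$. We claim that
\begin{equation}\label{claim}
\int_0^1I_s(u)du\geq-C\dot\delta(s)^2-\frac C{N\delta(s)} .
\end{equation}
The integral of the right side over $s$ is $O(N^{-2/3})$.

For $u<u_0$, either $\xi$ is linear or $q_*(u)=0$, so $I_s(u)\geq0$ by \eqref{mono}. Assume $u_0<1$ and let $q_0=q_*(u_0)$. Then $\xi''(q_0)>0$. Indeed, if $\xi''(0)=0$ then $f''(0)<0$, so the zeros of $f'$, and with them $\supp\mu$, cannot accumulate at $0$. We have
\[
\frac{\Delta_\xi(R,q)}{(R-q)^2}=\sum_{p\geq2}\beta_p^2\sum_{i=0}^{p-2}(i+1)q^iR^{p-2-i},
\]
and this is positive when $q\geq q_0$ and $R\geq-q$. By compactness there are $c_0,c_1>0$ such that, for $q\in[q_0,1]$ and $|R|\leq1$,
\begin{equation}\label{convex}
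\Delta_\xi(R,q)\geq c_0(R-q)^2-C1_{\{R<-q_0-c_1\}} .
\end{equation}

We bound $I_s(u)$ for $u\geq u_0$ in two ways. First, \eqref{convex} gives
\begin{equation}\label{low}
I_s(u)\geq-C\dot\delta^2-C\Pb(|R_u|>q_0+c_1).
\end{equation}
Second, let $t=\gamma_s(u)$, $P_u=|m_t|^2$ and $Y=m_t\cdot\sigma$. From $|\E_t\sigma^{\otimes p}-m_t^{\otimes p}|^2\geq0$ we get $\E_tR_u^p\geq2\E_tY^p-P_u^p$. As $\E_tR_u=\E_tY=P_u$, this yields
\[
\E_t\Delta_\xi(R_u,q_*(u))\geq\Delta_\xi(P_u,q_*(u))+2\E_t\Delta_\xi(Y,P_u).
\]
Since $\xi''(P_u)\geq0$, Taylor's formula gives $\Delta_\xi(Y,P_u)\geq-C|Y-P_u|^3$. Using \eqref{convex} for the first term,
\begin{equation}\label{high}
I_s(u)\geq\frac{c_0}2\E(P_u-q_*(u))^2-C\dot\delta^2-C\E|m_t\cdot(\sigma-m_t)|^3 .
\end{equation}

Fix $\epsilon>0$ with $u_0+3\epsilon<1$ and $q_*(u_0+3\epsilon)\leq q_0+c_1/4$. Apply Lemma \ref{tail} with $u'=u_0+\epsilon$, $u''=u_0+2\epsilon$, $b=q_0+c_1/2$ and $\rho=c_1/6$. Since $|m_t|^2$ is a submartingale, for $u\leq u'$ we obtain
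\[
\Pb(|R_u|>q_0+c_1)\leq C\int_{u_0+2\epsilon}^{u_0+3\epsilon}\E(P_w-q_*(w))^2dw+\frac C{N\delta}.
\]
Use \eqref{low} on $[u_0,u_0+\epsilon']$ and \eqref{high} on $[u_0+\epsilon',1)$. If $\epsilon'<\epsilon$ is a small enough constant, the first term of \eqref{high} absorbs the integral in the last display. On $[u_0+\epsilon',1)$ the profile $\gamma_s$ has slope at least $\delta$. So by \eqref{third2} the last term of \eqref{high} integrates to $O(1/(N\delta))$. This proves \eqref{claim}.

It remains to bound $F(0,\gamma_1)$. Write $\delta=\delta(1)$ and $\gamma=\xi'(q_*)=\xi_0'(q_*)$. Choose $\hat q<1$ with $T=\xi_0'(\hat q)\geq\sup\gamma+1$, and let $b=1/(1-\hat q)$. Restricting a Gaussian integral to the shell $1\leq|\sigma|^2\leq1+1/N$ shows that
\[
\log\int e^{z\cdot\sigma}d\lambda_N\leq\frac{|z|^2}{2Nb}+\frac N2(b-1-\log b)+C\log N .
\]
Solving \eqref{pde} with this quadratic terminal condition gives
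\[
2F(0,\gamma_1)\leq\int_0^T\frac{dt}{D_\delta(t)}+b-1-\log b-T+\frac{C\log N}N,
\]
where $D_\delta(t)=b-T+\int_0^1(\gamma+\delta\phi)\vee t\,du$. Let $y$ be the inverse of $\xi_0'$, so that $q_*=y\circ\gamma$. The functions $D_0(t)$ and $1/\hx_*(y(t))$ both have derivative $x_\gamma(t)$ and equal $b$ at $T$. Hence they coincide, and $\dot y=D_0^{-2}$. Since $D_\delta(t)\geq D_0(t)+\delta\int_{\{\gamma>t\}}\phi\,du$,
\[
\int_0^T\frac{dt}{D_\delta}\leq\int_0^{\hat q}\frac{ds}{\hx_*}-\delta\int_0^1\phi q_*du+C\delta^2 .
\]
Also, the left side of \eqref{fubini} equals $\int_0^{\hat q}(s/\hx_*(s))'ds=b-1$, so $b-1-T=-\int_0^1\gamma q_*du$. Altogether,
\[
2F(0,\gamma_1)\leq\cS(q_*)-\int_0^1\bigl(q_*\xi'(q_*)+\delta\phi q_*\bigr)du+CN^{-2/3}.
\]
Inserting this and \eqref{claim} in \eqref{guerra} proves the proposition.
\end{proof}

\noindent{\bf The lower bound without external field.} We now show that the errors in Theorem \ref{scheme} are compensated by the gains.

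\begin{proposition}\label{lower}
If $\beta_1=0$, then $N^{-1}\E\log Z_N\geq\cP(\xi)-CN^{-2/3}$.
\end{proposition}

\begin{proof}
If $\xi$ is quadratic, use Lemma \ref{twospin} with $\gamma=1/N$, together with $F(\xi,0)\geq F(\xi,\gamma)$. Otherwise we apply Theorem \ref{scheme}. With $\bar q$ the profile that it provides, define
\[
\cM(q)=\|\hx_{\bar q}-\hx_*\|_2^2+\int_0^1\Delta_\zeta(\bar q,q)du .
\]
We will choose $v$ and $\psi$, with $\zeta'(1)\leq C$, so that
\begin{equation}\label{goal1}
\cQ(\bar q)-\frac12\int_0^1\psi(\bar q)du\geq\cP(\xi)+\frac14\|\hx_{\bar q}-\hx_*\|_2^2-CN^{-2/3}
\end{equation}
and so that, for some $\alpha=\alpha(\xi)>0$, every $s$-stationary pair satisfies
\begin{equation}\label{goal2}
2\cE(q,\gamma)\leq\cM(q)+CN^{-2/3}+C\min\Bigl\{1,\ (Ns)^{-2/3}+\frac{N^{-2/3-\alpha}}s\Bigr\}.
\end{equation}
The minimum is nonincreasing in $s$, and its integral over $[0,1]$ is $O(N^{-2/3})$. So the proposition follows by letting $n\to\infty$ in Theorem \ref{scheme}. As $\cE\leq C$ always, we may ignore the first argument of the minimum.

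Write $e(u)=\E\xi_1(R_u)-\xi_1(q(u))=\E\Delta_{\xi_1}(R_u,q(u))$. The lowest levels are handled by \eqref{mono}: for $u_0<1/2$,
\begin{equation}\label{bottom}
\int_0^{u_0}e(u)du\leq\int_{u_0}^{2u_0}\E\xi_1(R_u)du\leq u_0\xi_1(q(2u_0))+\int_{u_0}^{2u_0}e(u)du .
\end{equation}
Below, $\eta$ is a small constant that is chosen last, and only the constants $C_\eta$ depend on it.

\smallskip
\emph{Case 1: $\mu(\{0\})=m_*>0$.} Take $v=0$. If $\xi''(0)>0$, take $\psi=0$. If $\xi''(0)=0$, then $\max f-f(t)\geq ct^2$ near $0$, and we let $\psi$ be a small multiple of $t^2$ times a smooth cutoff at the origin. Either way we can arrange $\zeta''\geq c$ and $\psi\leq\max f-f$. So \eqref{goal1} follows from \eqref{gap}.

Let $r_0=q(m_*/2)$. If $\bar q(3m_*/4)\leq r_0/2$, then $\Delta_\zeta(\bar q,q)\geq cr_0^2$ on $[m_*/2,3m_*/4]$. If not, then $x_*-x_{\bar q}\geq m_*/4$ on $[0,r_0/2]$, and \eqref{slope} applies. Hence $r=\max(r_0,N^{-2/9})$ satisfies
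\[
r^3\leq C\cM(q)+N^{-2/3}.
\]
Take $u_0=\eta r$ in \eqref{bottom}; the first term on the right is at most $C\eta r^3$. We have $e(u)\leq C\Var R_u$, and we apply Lemma \ref{block} with $k=cNs$ at the points $u=2^lu_0$. We use the bound $r$ on $q$ when $4u\leq m_*/2$, and the bound $1$ for the boundedly many remaining $u$. Summing,
\[
\cE\leq C\eta r^3+C_\eta\Bigl((Ns)^{-2/3}+\frac1{Nsr}\Bigr).
\]
For small $\eta$ this is \eqref{goal2}, with $\alpha=1/9$.

\smallskip
\emph{Case 2: $\mu(\{0\})=0$.} We first identify $\mu$ near the origin. Let $q_0=\min\supp\mu$. If $q_0>0$, then $f'$ is strictly convex on $[0,q_0]$ and vanishes at both ends, which contradicts $f''(q_0)\leq0$. So $\supp\mu$ accumulates at $0$, and so do the zeros of $f''$. In particular $\xi''(0)>0$.

Let $\mathfrak d=(\xi'')^{-1/2}$, so that $f''$ has the sign of $\hx_*-\mathfrak d$. Then $\mathfrak d'(0)=\hx_*'(0)=0$, that is, $\beta_3=0$. Let $j+3\geq4$ be the smallest $p>2$ with $\beta_p>0$. Then $\mathfrak d$ is strictly concave near $0$. On a gap of $\supp\mu$ near $0$, the function $\hx_*-\mathfrak d$ would be strictly convex and nonpositive at both ends. This would give $f''<0$ in the gap, although $f'$ vanishes at both ends. So there are no such gaps, and near $0$ we have $x_*=-\mathfrak d'$. Consequently there is $u_1>0$ such that
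\[
x_*'(t)\asymp t^{j-1}\quad\text{for }0<t\leq4q_*(u_1),\qquad q_*(u)\asymp u^{1/j}\quad\text{for }u\leq u_1 .
\]

Take $v=\xi''(0)$. Then $\xi_1''(t)\asymp t^{j+1}$ on $[0,1]$ and $|\xi_1''(t)|\leq C|t|^{j+1}$ on $[-1,1]$. Define $a_N$ by $a_N^{2j+3}=N^{-2/3}$, and note that
\[
Na_N^{j+1}=N^{2/3+\alpha},\qquad\alpha=\frac1{3(2j+3)} .
\]
Let $\psi(t)=c\,a_N^{j+3}\chi(t/a_N)$, where $\chi\geq0$ is smooth, equals $t^2$ on $[0,1/2]$ and vanishes on $[1,\infty)$. For small $c$,
\[
\zeta''(t)\asymp(t+a_N)^{j+1}.
\]
By \eqref{slope} on $[a_N,2a_N]$,
\[
\int_0^1\psi(\bar q)du\leq Ca_N^{j+3}x_{\bar q}(a_N)\leq Ca_N^{j+3}\bigl(x_*(2a_N)+a_N^{-3/2}\|\hx_{\bar q}-\hx_*\|_2\bigr).
\]
Together with \eqref{gap} and Young's inequality, this gives \eqref{goal1}.

We turn to \eqref{goal2}. Call a level $u\in(0,u_1]$ \emph{misplaced} if $q(u)\notin[r/4,4r]$, where $r=q_*(u)$. In that case
\begin{equation}\label{margin}
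\cM(q)\geq cr^{2j+3}.
\end{equation}
To see this, suppose first that $q(u)>4r$, and let $u'=x_*(3r/2)$. If $\bar q(u')\leq2r$, then $\Delta_\zeta(\bar q,q)\geq cr^{j+3}$ on $[u,u']$, an interval of length at least $cr^j$. Otherwise $x_*-x_{\bar q}\geq cr^j$ on $[7r/4,2r]$, and \eqref{slope} applies. Suppose next that $q(u)<r/4$, and let $u'=x_*(3r/4)$. If $\bar q(u')\geq r/2$, then $\Delta_\zeta(\bar q,q)\geq cr^{j+3}$ on $[u',u]$. Otherwise $x_{\bar q}-x_*\geq cr^j$ on $[r/2,5r/8]$. This proves \eqref{margin}.

Let $\bar u$ be the supremum of $a_N^j$ and all misplaced levels. Put $a=\bar u^{1/j}$ and $r(u)=(u\vee\bar u)^{1/j}$. By \eqref{margin} and the monotonicity of $q$,
\begin{equation}\label{placed}
a^{2j+3}\leq C\cM(q)+N^{-2/3},\qquad q(u)\leq Cr(u)\quad\text{for all }u .
\end{equation}
If $\bar u<u_1$, then also $q(u)\geq cr(u)$ for all $u>\bar u$. For a large constant $D$, Taylor's formula gives
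\begin{equation}\label{split}
e(u)\leq Cr(u)^{j+1}\Var R_u+C\E|R_u|^{j+3}1_{\{|R_u|>Dr(u)\}} .
\end{equation}

We estimate the second term first. We claim that, for $D$ large enough and all $r\geq r(u)$,
\begin{equation}\label{tails}
\Pb(|R_u|>Dr)\leq\frac C{Ns\,r^{3j+7/2}} .
\end{equation}
We may assume that $r\leq1/D$. Let $u'=2r^j$ and $u''=C_1u'$, with a constant $C_1$ chosen so that $q_*(u'')\geq32q_*(u')$. For large $D$ we have $[u',4u'']\subset(\bar u,u_1]$, so no level in this interval is misplaced. Hence $q(u'')\geq2q(u')\geq cr$ and $q(4u'')\leq C_2r$. By stationarity,
\[
\gamma(u'')-\gamma(u')\geq cs\,r^{j+2},
\]
and Lemma \ref{block} applies at $u''$ with $k=cNs\,r^{j+1}$. So \eqref{block2} gives $\Pb(|m_t|^2>2C_2r)\leq C/(Ns\,r^{3j+3})$ for $t\leq\gamma(u'')$. Now Lemma \ref{tail} with $b=2C_2r$ and $\rho=r$ proves \eqref{tails}, provided $D\geq2C_2+3$.

Summing \eqref{tails} over $r=2^lr(u)$, the second term of \eqref{split} is at most $C/(Ns\,r(u)^{2j+1/2})$. Its integral over all levels is at most
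\[
\frac C{Ns\,a^{j+1/2}}\leq\frac C{Ns\,a_N^{j+1}} .
\]

Take $u_0=\eta\bar u$ in \eqref{bottom}. The first term on the right there is at most $C\eta a^{2j+3}$. It remains to integrate $r(u)^{j+1}\Var R_u$ over $[u_0,1)$, which we do by applying Lemma \ref{block} at the points $u=2^lu_0<1$.

Consider first the points with $u>4\bar u/u_1$. If there are any, then $\bar u<u_1$, and we may take $r\asymp u^{1/j}$ and $k=cNs\,r^{j+1}$. Such a point contributes at most
\[
Cr^{j+1}\Bigl(\frac{r^{2/3}}{k^{2/3}u^{1/3}}+\frac1{ku}\Bigr)\leq C\Bigl(\frac{u^{1/j}}{(Ns)^{2/3}}+\frac1{Nsu}\Bigr).
\]
The sum over these points is at most $C(Ns)^{-2/3}+C/(Ns\,a_N^j)$.

The other points number at most $C_\eta$. For them we take $r\asymp a$ and $k=cNs\,a_N^{j+1}$, which is where $\psi$ is needed. By Young's inequality, their total contribution is at most
\[
C_\eta\Bigl((a^{2j+3})^{1/3}(a/k)^{2/3}+a/k\Bigr)\leq\eta a^{2j+3}+\frac{C_\eta}k .
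\]
Collecting the estimates,
\[
\cE\leq C\eta a^{2j+3}+C_\eta\Bigl((Ns)^{-2/3}+\frac1{Ns\,a_N^{j+1}}\Bigr).
\]
By \eqref{placed}, this is \eqref{goal2} once $\eta$ is small.
\end{proof}

\noindent{\bf Removing the external field.} We pass to a band around a point of squared norm $\min\supp\mu$, following the decomposition of \cite{Sub24,HS}. The point is found by an iteration with exact Gaussian conditioning, in the manner of Bolthausen \cite{Bol14}, which we run for $O(N^{1/3})$ steps.

\begin{proposition}\label{field}
The conclusion of Proposition \ref{lower} also holds when $\beta_1>0$.
\end{proposition}

\begin{proof}
Let $q_0=\min\supp\mu$ and $L=\hx_*(0)$. Since $f'(0)>0$, we have $q_0>0$. On $[0,q_0]$ the function $f'(t)=\xi'(t)-t/L^2$ is convex, with $f'(q_0)=0$ and $f''(q_0)\leq0$. It is either affine or has a positive second derivative on $(0,q_0]$. In both cases
\begin{equation}\label{parabola}
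f'(t)\geq c(q_0-t)^2\qquad\text{on }[0,q_0].
\end{equation}
The function $\bar\xi(s)=\Delta_\xi(q_0+(1-q_0)s,q_0)$ is a mixture without a linear term. By the optimality criterion, its minimizer is $(q_*-q_0)/(1-q_0)$. Substituting in $\cQ$ and using $\xi'(q_0)=q_0/L^2$, we find
\begin{equation}\label{decomp}
\cP(\xi)=\frac{q_0}L+\frac12\log(1-q_0)+\cP(\bar\xi).
\end{equation}

Let $\epsilon=N^{-2/3}$, $t_0=0$ and $t_{i+1}=\min\{q_0,(1+\epsilon)L^2\xi'(t_i)\}$. By \eqref{parabola}, each step before the last has length at least $c\epsilon+c(q_0-t_i)^2$. So $q_0$ is reached after $n\leq C\epsilon^{-1/2}=CN^{1/3}$ steps. Put $h_0=\xi'(0)$ and $h_i=\xi'(t_i)-\xi'(t_{i-1})$. Then $t_{i+1}-t_i\leq(1+\epsilon)L^2h_i$.

Regard $H_N$ as a function on the unit ball, and start from $y_0=0$ and $E_0=\R^N$. Let $w_i$ be the projection of $\nabla H_N(y_i)$ on $E_i$, and set
\[
y_{i+1}=y_i+\sqrt{t_{i+1}-t_i}\,\frac{w_i}{|w_i|},\qquad E_{i+1}=E_i\cap w_i^\perp .
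\]
For $\tau\in E_i$ write $H_N(y_i+\tau)=H_N(y_i)+w_i\cdot\tau+H^i(\tau)$. We claim that, given $w_0,\ldots,w_{i-1}$, the vector $w_i$ and the process $H^i$ are independent centered Gaussians on $E_i$, with covariances $Nh_i\,\mathrm{Id}$ and $N\Delta_\xi(t_i+\tau\cdot\tau',t_i)$. This is clear for $i=0$. The induction step follows by splitting $H^i(y_{i+1}-y_i+\tau)$, $\tau\in E_{i+1}$, into its independent components of degree $0$, $1$ and at least $2$. The component of degree $0$ is centered, so
\[
\E H_N(y_n)=\sum_{i<n}\sqrt{t_{i+1}-t_i}\,\E|w_i|\geq(N-n)\sum_{i<n}\sqrt{(t_{i+1}-t_i)h_i}\geq\frac{Nq_0}L-CN^{1/3}.
\]

Write $\sigma\in S_N$ as $y+\sqrt{1-|y|^2}\,\omega$, with $y\in E_n^\perp$ and $\omega$ a unit vector in $E_n$. Under $\lambda_N$, the vector $\omega$ is uniform, and $y$ is independent of it with density at least $(cN)^{n/2}(1-|y|^2)^{N/2}$. Restrict $y$ to the ball of radius $\sqrt{n/N}$ around $y_n$, whose volume is at least $(c/N)^{n/2}$, and apply Jensen's inequality in $y$. The terms linear in $y-y_n$ average to zero. The remainder is $O(n)$ in expectation, by the standard bound $\E\sup_{|\sigma|\leq1}(|\nabla H_N|+\|\nabla^2H_N\|_{\rm op})\leq CN$. Therefore
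\[
\E\log Z_N\geq\E\log\int e^{H_N(y_n+\sqrt{1-q_0}\,\omega)}d\omega+\frac N2\log(1-q_0)-Cn .
\]
As a function of $\omega$, the exponent is the sum of $H_N(y_n)$, a Hamiltonian with mixture $\bar\xi$ in dimension $N-n$, and an independent centered process. The last of these can be dropped by Jensen's inequality. Proposition \ref{lower} for $\bar\xi$ and \eqref{decomp} now finish the proof.
\end{proof}

\noindent{\bf Proof of Theorem \ref{main}.} Propositions \ref{upper}, \ref{lower} and \ref{field} give \eqref{eq:main} for large $N$, and hence for all $N$ after enlarging $C$.

For the second assertion, let $v=2\beta_2^2>1$. The minimizer is the constant $1-v^{-1/2}$, and $\cP(\xi)=\sqrt v-\frac34-\frac14\log v$. Write $H_N(\sigma)=\frac N2\sqrt v\,\sigma\cdot G\sigma$, where $G$ is a GOE matrix with eigenvalues $\lambda_1\geq\cdots\geq\lambda_N$ and limiting spectrum $[-2,2]$. Let $b=\lambda_1+1/N$. Restricting a Gaussian integral to the shell $1-1/N\leq|\sigma|^2\leq1$ gives
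\[
\log Z_N\leq\frac N2(\sqrt v\,b-1)-\frac N4\log v-\frac12\log\det(b-G)+C\log N .
\]
Let $\ell_i$ be the quantiles of the semicircle law of variance $1$, as in Lemma \ref{twospin}. By eigenvalue rigidity \cite{EYY12}, outside an event of probability $N^{-10}$,
\[
|\lambda_i-\ell_i|\leq N^{-2/3+1/100}\min(i,N+1-i)^{-1/3}\qquad\text{for all }i .
\]
Use $b-\lambda_i\geq1/N$ for $i\leq N^{1/6}$, and expand $\log(b-\lambda_i)$ around $2-\ell_i$ for the other $i$. The semicircle averages of $\log(2-t)$ and $1/(2-t)$ are $1/2$ and $1$. So on the rigidity event,
\[
\log\det(b-G)\geq N/2+N(\lambda_1-2)-CN^{1/4}.
\]
The exceptional event is negligible because $|\log Z_N|\leq CN\|G\|_{\rm op}$. Hence
\[
\E\log Z_N\leq N\cP(\xi)+\frac N2(\sqrt v-1)\E(\lambda_1-2)+CN^{1/4}.
\]
The variable $N^{2/3}(\lambda_1-2)$ converges in law to the Tracy-Widom distribution \cite{TW96}, and its upper tail decays exponentially, uniformly in $N$ \cite{LR10}. Thus the upper limit of its expectation is at most the Tracy-Widom mean, which is $-1.206\ldots$ \cite{Bor10}. Since this number is negative, the proof is complete.\hfill$\Box$

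\begin{thebibliography}{99}

\bibitem{ASS03} M. Aizenman, R. Sims and S. L. Starr. Extended variational principle for the Sherrington-Kirkpatrick spin-glass model. \emph{Phys. Rev. B} 68 (2003), 214403.

\bibitem{AL} P. M. Aronow and P. Lopatto. Quantitative Parisi formulas and fluctuations in the Sherrington-Kirkpatrick model. arXiv:2609.09103 (2026).

\bibitem{AC15} A. Auffinger and W.-K. Chen. The Parisi formula has a unique minimizer. \emph{Comm. Math. Phys.} 335 (2015).

\bibitem{BL16} J. Baik and J. O. Lee. Fluctuations of the free energy of the spherical Sherrington-Kirkpatrick model. \emph{J. Stat. Phys.} 165 (2016).

\bibitem{BS22} E. Bates and Y. Sohn. Free energy in multi-species mixed $p$-spin spherical models. \emph{Electron. J. Probab.} 27 (2022), no. 52.

\bibitem{Bol14} E. Bolthausen. An iterative construction of solutions of the TAP equations for the Sherrington-Kirkpatrick model. \emph{Comm. Math. Phys.} 325 (2014).

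\bibitem{Bor10} F. Bornemann. On the numerical evaluation of distributions in random matrix theory: a review. \emph{Markov Process. Related Fields} 16 (2010).

\bibitem{BrL} H. J. Brascamp and E. H. Lieb. On extensions of the Brunn-Minkowski and Pr\'ekopa-Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation. \emph{J. Funct. Anal.} 22 (1976).

\bibitem{HBC} H.-B. Chen. Free energy of spherical vector spin glasses. arXiv:2611.00710 (2026).

\bibitem{CM} H.-B. Chen and J.-C. Mourrat. Free energy of non-convex multi-species spherical spin glasses. arXiv:2609.32710 (2026).

\bibitem{Chen13} W.-K. Chen. The Aizenman-Sims-Starr scheme and Parisi formula for mixed $p$-spin spherical models. \emph{Electron. J. Probab.} 18 (2013), no. 94.

\bibitem{CS92} A. Crisanti and H. J. Sommers. The spherical $p$-spin interaction spin glass model: the statics. \emph{Z. Phys. B} 87 (1992).

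\bibitem{DE02} I. Dumitriu and A. Edelman. Matrix models for beta ensembles. \emph{J. Math. Phys.} 43 (2002).

\bibitem{Eld20} R. Eldan. Taming correlations through entropy-efficient measure decompositions with applications to mean-field approximation. \emph{Probab. Theory Related Fields} 176 (2020).

\bibitem{EYY12} L. Erd\H{o}s, H.-T. Yau and J. Yin. Rigidity of eigenvalues of generalized Wigner matrices. \emph{Adv. Math.} 229 (2012).

\bibitem{Gue03} F. Guerra. Broken replica symmetry bounds in the mean field spin glass model. \emph{Comm. Math. Phys.} 233 (2003).

\bibitem{Ho} F.-H. Ho. Convergence of the free energy of vector spin glasses with non-convex interactions. arXiv:2609.39307 (2026).

\bibitem{HS} B. Huang and M. Sellke. A constructive proof of the spherical Parisi formula. arXiv:2311.15495 (2023).

\bibitem{Ko} J. Ko. Free energy of multiple systems of spherical spin glasses with constrained overlaps. \emph{Electron. J. Probab.} 25 (2020).

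\bibitem{LR10} M. Ledoux and B. Rider. Small deviations for beta ensembles. \emph{Electron. J. Probab.} 15 (2010).

\bibitem{Pan13} D. Panchenko. The Parisi ultrametricity conjecture. \emph{Ann. of Math.} 177 (2013).

\bibitem{Sub17} E. Subag. The geometry of the Gibbs measure of pure spherical spin glasses. \emph{Invent. Math.} 210 (2017).

\bibitem{Sub21} E. Subag. Following the ground states of full-RSB spherical spin glasses. \emph{Comm. Pure Appl. Math.} 74 (2021).

\bibitem{Sub24} E. Subag. Free energy landscapes in spherical spin glasses. \emph{Duke Math. J.} 173 (2024).

\bibitem{Tal06} M. Talagrand. Free energy of the spherical mean field model. \emph{Probab. Theory Related Fields} 134 (2006).

\bibitem{TW96} C. A. Tracy and H. Widom. On orthogonal and symplectic matrix ensembles. \emph{Comm. Math. Phys.} 177 (1996).

\end{thebibliography}

\end{document}
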